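\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathbf I}
\newcommand{\dz}{\,dz}
\newcommand{\dx}{\,dx}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[Potential estimates for parabolic systems]{Riesz potential estimates for parabolic systems of Uhlenbeck type with measure data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the gradient of a solution of the parabolic $p$-Laplace system with measure data is bounded pointwise by the caloric Riesz potential of the measure. Such estimates were known for single equations and for elliptic systems. Our result holds for all $p>\frac{2n}{n+1}$, a threshold that cannot be lowered, and more generally for systems with Orlicz growth, which need be neither degenerate nor singular. We also obtain a criterion for the continuity of the gradient and the existence of solutions for every finite measure.
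\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the gradient of solutions $u:J\times\Omega\to\R^N$ of the system
\begin{equation}\label{eq:p}
 \partial_tu-\dv\big(|\nabla u|^{p-2}\nabla u\big)=\mu
\end{equation}
and of its version with Orlicz growth,
\begin{equation}\label{eq:phi}
 \partial_tu-\dv\Big(\frac{\phi'(|\nabla u|)}{|\nabla u|}\nabla u\Big)=\mu .
\end{equation}
Here $J$ is an open interval, $\Omega\subset\R^n$ is open, and $\mu$ is an $\R^N$-valued Radon measure. For the heat equation, the fundamental solution bounds $|\nabla u|$ pointwise by the caloric Riesz potential of order one of $|\mu|$. Our main result, Theorem~\ref{thm:main}, says that the same potential controls the gradient for \eqref{eq:phi}.

Solutions with $\mu=0$ are called $p$-caloric and $\phi$-caloric, respectively. DiBenedetto and Friedman \cite{DF85,DiB93} proved that $p$-caloric maps have H\"older continuous gradients. For Orlicz growth, Lieberman \cite{Lie06} derived H\"older continuity of the gradient from its boundedness. Diening, Scharle and Schwarzacher \cite{DSS} proved boundedness when $\nabla u\in L^2_{\loc}$, and Ok, Scilla and Stroffolini \cite{OSS} removed this integrability assumption. A main motivation given in \cite{DSS} is the theory of inhomogeneous systems, including pointwise potential estimates.

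Potential estimates for non-linear equations start with Kilpel\"ainen and Mal\'y \cite{KM94}. Gradient estimates for elliptic equations are due to Mingione \cite{Min11}, Duzaar and Mingione \cite{DM11}, Kuusi and Mingione \cite{KM13a} and, for Orlicz growth, Baroni \cite{Bar15}. For the scalar equation \eqref{eq:p}, Kuusi and Mingione proved Riesz potential estimates for $p\ge2$ in \cite{KM14a} and for $2-\frac1{n+1}<p\le2$ in \cite{KM13b}. Dong and Zhu \cite{DZ22} reached $p>\frac{2n}{n+1}$.

These proofs compare $u$ with a solution $h$ of the homogeneous problem by testing with truncations of $u-h$. For systems the resulting terms have no sign. In the elliptic case Kuusi and Mingione \cite{KM18} overcame this difficulty for $p\ge2$; see \cite{CKW} for superquadratic Orlicz growth. For parabolic systems, the closest results that we know are the gradient bounds and the continuity theorem of \cite{KM12,KM14b}. They concern energy solutions whose right-hand side is a function. To our knowledge, no pointwise gradient estimate with measure data was available for \eqref{eq:p} when $N>1$ and $p\ne2$. For \eqref{eq:phi} we know of none even when $N=1$; compare the recent discussion in \cite{Ant26}.

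Our proof rests on one estimate. For an affine map $\ell$, the contribution of the set $\{|u-\ell|>k\}$ is \emph{superlinearly} small in terms of the data (Lemma~\ref{lem:gain}). We can therefore cut this set off. What remains is a bounded map of finite energy that solves the system up to a small error. If $\ell$ is constant, we compare it with a $\phi$-caloric map by a plain energy estimate. If $\nabla\ell\neq0$ and $u$ is close to $\ell$, we compare it with a solution of the linearized system. Neither step distinguishes between degenerate and singular growth, or needs $\nabla u$ to be integrable.

Several ingredients are classical. The level set estimates follow Boccardo and Gallou\"et \cite{BG89}, radial truncations for systems were used in \cite{DHM97}, and the equation for the truncated map is that of renormalized solutions \cite{BM97}. The plan of combining an approximation lemma with a separate linearization near affine maps is taken from \cite{KM18}.

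\section{Notations and main results}

Let $n\ge2$ and $N\ge1$. We write $z=(t,x)$ and
\[
 Q_r^\alpha(z_0):=(t_0-\alpha r^2,t_0]\times B_r(x_0),\qquad
 \I^\alpha(z_0,R):=\int_0^R\frac{|\mu|(Q^\alpha_r(z_0))}{r^{n+1}}\,\frac{dr}r .
\]
We omit $\alpha$ if $\alpha=1$ and $z_0$ if $z_0=0$. For $P\in\R^{N\times n}$ let $A(P):=\phi'(|P|)P/|P|$, with $A(0)=0$.

\begin{assumption}\label{ass}
Let $\phi\in C^1([0,\infty))\cap C^2((0,\infty))$ with $\phi(0)=\phi'(0)=0$ and $\phi'>0$ on $(0,\infty)$. There are $\frac{2n}{n+1}<p\le q<\infty$ and a modulus of continuity $\omega$ such that for all $t>0$ and $|s-t|<t/2$
\[
 p-1\le\frac{t\phi''(t)}{\phi'(t)}\le q-1,\qquad
 |\phi''(s)-\phi''(t)|\le\omega\Big(\frac{|s-t|}t\Big)\phi''(t).
\]
\end{assumption}

Apart from the lower bound on $p$, these are the hypotheses of \cite[Assumptions 2.1 and 2.6]{DSS}. They allow $p<2<q$. Unless stated otherwise, constants depend only on $n,N,p,q,\omega$. We write $f\eqsim g$ if $c^{-1}g\le f\le cg$.

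As in \cite{BG89,KM18}, solutions with measure data are defined by approximation.

\begin{definition}\label{def}
If $\mu\in L^1_{\loc}$, an \emph{energy solution} is a distributional solution $u\in C(J;L^2_{\loc}(\Omega))$ of \eqref{eq:phi} with $\phi(|\nabla u|)\in L^1_{\loc}$. If $\mu$ is a Radon measure, $u$ is an \emph{approximable solution} if there are energy solutions $u_j$ with data $\mu_j$ and a field $\sigma$ such that
\[
 u_j\to u,\quad A(\nabla u_j)\to\sigma\quad\text{in }L^1_{\loc},\qquad
 \mu_j\to\mu\quad\text{in distributions},
\]
and $\limsup_j|\mu_j|(K)\le|\mu|(K)$ for all compact $K\subset J\times\Omega$. We put $\nabla u:=A^{-1}(\sigma)$.
\end{definition}

Energy solutions are approximable. By Corollary~\ref{cor:basic} below, smooth compactly supported truncations $S(u)$ have the weak gradient $S'(u)\nabla u$. So $\nabla u$ is determined by $u$, although it may fail to be integrable for small $p$. We call $z_0$ a \emph{Lebesgue point} if $\fint_{Q_r(z_0)}|\sigma-\sigma(z_0)|\dz\to0$ as $r\to0$. Almost every point has this property, and it does not change if $Q_r$ is replaced by $Q_r^\alpha$.

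\begin{theorem}\label{thm:main}
Let $\phi$ satisfy Assumption~\ref{ass} and put $\rho(t):=\phi'(t)^{\frac{n+1}2}t^{\frac{1-n}2}$. Let $u$ be an approximable solution of \eqref{eq:phi}. Then for every Lebesgue point $z_0$, every cylinder $Q:=Q_R^\alpha(z_0)\Subset J\times\Omega$ and every $b\in\R^N$,
\begin{multline}\label{eq:main}
 \min\Big\{\frac{|\nabla u(z_0)|}{\alpha},\ \alpha^{\frac{n-1}2}\rho(|\nabla u(z_0)|)\Big\}\\
 \le c\fint_Q\Big(\frac{|u-b|}{\alpha R}+\phi'(|\nabla u|)\Big)\dz+\frac c\alpha\,\I^\alpha(z_0,R).
\end{multline}
\end{theorem}

The function $\rho$ increases to infinity, since $t\rho'(t)/\rho(t)\ge\frac12((n+1)p-2n)>0$. The form of \eqref{eq:main}, with a minimum and a free parameter $\alpha$, is modelled on \cite[Theorem 2.2]{DSS}. There $\mu=0$, and the right-hand side contains the means of $|\nabla u|^2$ and $\phi(|\nabla u|)$. Here only the quantities that occur in the distributional formulation are needed.

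The choices $\alpha=1$ and $\alpha=\lambda^{2-p}$ give the following for the model system.

\begin{corollary}\label{cor:p}
Let $p>\frac{2n}{n+1}$ and $\nu:=(n+1)p-2n$. Let $u$ be an approximable solution of \eqref{eq:p} and $z_0$ a Lebesgue point. If $Q_R(z_0)\Subset J\times\Omega$, then
\[
 \min\big\{|\nabla u(z_0)|,|\nabla u(z_0)|^{\frac\nu2}\big\}
 \le c\fint_{Q_R(z_0)}\Big(\frac{|u-b|}R+|\nabla u|^{p-1}\Big)\dz+c\,\I(z_0,R).
\]
If $\lambda>0$, $\alpha=\lambda^{2-p}$ and $Q_R^\alpha(z_0)\Subset J\times\Omega$, then
\[
 c\fint_{Q_R^\alpha(z_0)}\Big(\frac{|u-b|}R+\lambda^{2-p}|\nabla u|^{p-1}\Big)\dz+c\,\I^\alpha(z_0,R)\le\lambda
 \quad\Longrightarrow\quad|\nabla u(z_0)|\le\lambda .
\]
\end{corollary}

For $p\ge2$, the first estimate on $Q_{R/2}(z_0)$ and the parabolic Poincar\'e inequality yield
\[
 |\nabla u(z_0)|\le c\,\I(z_0,R)+c\fint_{Q_R(z_0)}(1+|\nabla u|)^{p-1}\dz .
\]
For $N=1$ this is the estimate of \cite{KM14a}.

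\begin{remark}
Suppose that $u$ and $\mu$ do not depend on time. Choosing $\alpha=v/\phi'(v)$ with $v=|\nabla u(x_0)|$ in \eqref{eq:main}, we obtain
\[
 \phi'(|\nabla u(x_0)|)\le c\,\phi'\Big(\fint_{B_R}\frac{|u-b|}R\dx\Big)+c\fint_{B_R}\phi'(|\nabla u|)\dx+c\int_0^R\frac{|\mu|(B_r)}{r^{n-1}}\frac{dr}r ,
\]
with all balls centred at $x_0$. This is the elliptic estimate of \cite{KM18}, here also for subquadratic and Orlicz growth.
\end{remark}

\begin{remark}
The threshold $\frac{2n}{n+1}$ cannot be lowered, even for $N=1$ and $\mu=0$. Let $1<p<\frac{2n}{n+1}$, $\beta:=(2n-(n+1)p)^{-1}$ and $c_p:=\frac{2-p}p\beta^{1/(p-1)}$. The well-known Barenblatt-type functions
\[
 u_\varepsilon(t,x):=(1-t)^{n\beta}\Big(\varepsilon+c_p\big((1-t)^\beta|x|\big)^{\frac p{p-1}}\Big)^{-\frac{p-1}{2-p}}
\]
satisfy $|\nabla u_\varepsilon|^{p-2}\nabla u_\varepsilon=-\beta xu_\varepsilon/(1-t)$ and are $p$-caloric for $t<1$. On $Q_1$ we have $u_\varepsilon+|\nabla u_\varepsilon|^{p-1}\le c|x|^{-p/(2-p)}$, which is integrable. But $\sup_{Q_{1/2}}|\nabla u_\varepsilon|\to\infty$ as $\varepsilon\to0$. So the right-hand side of \eqref{eq:main} does not control the gradient. We make no claim at $p=\frac{2n}{n+1}$.
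\end{remark}

The proof of Theorem~\ref{thm:main} also gives continuity of the gradient and existence of solutions.

\begin{theorem}\label{thm:cont}
In the setting of Theorem~\ref{thm:main}, suppose that $\I(\cdot,R)\to0$ locally uniformly as $R\to0$. Then $\nabla u$ has a continuous representative.
\end{theorem}

The hypothesis holds if $\mu$ belongs to the Lorentz space $L^{n+2,1}$, the case treated for \eqref{eq:p} in \cite{KM14b}. It also holds for singular measures with $|\mu|(Q_r(z))\le cr^{n+1}|\log r|^{-1-\varepsilon}$ for all $z$ and all small $r$.

\begin{theorem}\label{thm:ex}
Let $\phi$ satisfy Assumption~\ref{ass}, let $J\times\Omega$ be bounded, and let $\mu$ be a finite measure. Let $u_j$ be the energy solutions with zero initial and boundary values whose data $\mu_j$ are mollifications of $\mu$. Then a subsequence converges in $L^1(J\times\Omega)$ to an approximable solution of \eqref{eq:phi}.
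\end{theorem}

We use the regularity of $\phi$-caloric maps in the following form. The gradient bound is due to Ok, Scilla and Stroffolini \cite{OSS} and needs only $p>\frac{2n}{n+2}$. Given this bound, the H\"older estimate is \cite[Corollary 2.1]{Lie06}; see \cite[Theorem 2.7]{DSS}. For power functions both are in \cite{DiB93}.

\begin{theorem}\label{thm:hom}
Let $\phi$ satisfy Assumption~\ref{ass} with $\phi'(1)=1$. Let $h$ be an energy solution with $\mu=0$ on an open cylinder $\mathcal Q$, and let $\int_{\mathcal Q}\phi(|\nabla h|)\dz\le M$. Then $\|\nabla h\|_{C^{0,\beta}(\mathcal Q')}\le K$ for every cylinder $\mathcal Q'\Subset\mathcal Q$, where $\beta>0$ and $K$ depend only on $n,N,p,q,\omega,M,\mathcal Q,\mathcal Q'$.
\end{theorem}

\section{Truncations}

We may assume $p\le2\le q$. The shifted functions $\phi_a$, $a\ge0$, are defined by $\phi_a(0)=0$ and $\phi_a'(t)=\phi'(a+t)\,t/(a+t)$, so that $\phi_0=\phi$. For $s,t>0$ they satisfy
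\begin{gather}
 \min\{s^{p-1},s^{q-1}\}\le\frac{\phi_a'(st)}{\phi_a'(t)}\le\max\{s^{p-1},s^{q-1}\},\label{eq:index}\\
 \phi_a'(t)\le\phi_a'(s)+s^{-1}t\,\phi_a'(t).\label{eq:young}
\end{gather}
Moreover $\phi_a(t)\eqsim t\phi_a'(t)$, and $\phi^*(\phi'(t))\eqsim\phi(t)$ for the conjugate function $\phi^*$. By \cite{DE08},
\begin{equation}\label{eq:mono}
\begin{aligned}
 (A(P')-A(P)):(P'-P)&\eqsim\phi_{|P|}(|P'-P|),\\
 |A(P')-A(P)|&\eqsim\phi'_{|P|}(|P'-P|).
\end{aligned}
\end{equation}

In this section $u$ is an energy solution near $\overline{Q_1}$. We write
\[
 \sigma:=A(\nabla u),\qquad e:=\sigma:\nabla u=\phi'(|\nabla u|)|\nabla u|,\qquad w:=u-Px-b,
\]
where $P\in\R^{N\times n}$ and $b\in\R^N$. Let $T\in C^2(\R^N)$ have bounded first and second derivatives, and let $\Sigma$ be a constant matrix. Then
\begin{equation}\label{eq:ren}
 \partial_tT(w)-\dv\big(T'(w)(\sigma-\Sigma)\big)+(\sigma-\Sigma):T''(w)\nabla w=T'(w)\mu .
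\end{equation}
To see this, mollify the system and multiply by $T'$ of the mollified $w$. The limit can be taken because $\nabla w\in L^\phi$, $\sigma\in L^{\phi^*}$ and $\mu\in L^1$.

We will also apply \eqref{eq:ren} to the components of the truncation
\[
 S_k(y):=\chi(|y|/k)\,y .
\]
Here $\chi$ is smooth, $0\le\chi\le1$, $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Thus $|S_k(y)|\le\min\{|y|,2k\}$, $|S_k'|\le c$ and $|S_k''|\le c/k$.

In the rest of this section $\frac12\le r<r'\le1$, and constants may depend on $r'-r$.

\begin{lemma}\label{lem:cacc}
Let $l>0$, and let $X>0$ satisfy
\begin{equation}\label{eq:X}
 X\ge\int_{Q_{r'}\cap\{|w|>l\}}\Big(|w|+\Big(1+\frac{|P|}l\Big)\big(|\sigma|+\phi'(|P|)\big)\Big)\dz+\int_{Q_{r'}}|\mu|\dz .
\end{equation}
Then for all $L\ge2l$
\begin{equation}\label{eq:cacc}
 \sup_{-r^2<t\le0}\int_{B_r\cap\{|w(t)|>L\}}|w|\dx+\frac1L\int_{Q_r\cap\{L<|w|\le2L\}}\big(e+\phi(|P|)\big)\dz\le cX .
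\end{equation}
\end{lemma}

\begin{proof}
Fix a smooth convex function $\psi$ with $\psi=0$ on $[0,\frac12]$, $\psi''>0$ on $(\frac12,3)$ and $\psi'=1$ on $[3,\infty)$. Let $T(y):=L\psi(|y|/L)$. Then $T$ vanishes for $|y|\le l$, and
\[
 0\le T(y)\le|y|,\qquad|T'|\le1,\qquad0\le T''\le c/L .
\]
Furthermore $T(y)\ge|y|/c$ for $|y|\ge L$, and $T''(y)\ge1/(cL)$ for $L\le|y|\le2L$. Since $\sigma$ is a non-negative multiple of $\nabla u$,
\[
 \sigma:T''(w)\nabla w=\sigma:T''(w)\nabla u-\sigma:T''(w)P
 \ge\frac e{cL}\mathbf 1_{\{L<|w|\le2L\}}-\frac{c|P|}L|\sigma|\mathbf 1_{\{|w|>l\}} .
\]
Take $\Sigma=0$ in \eqref{eq:ren}. Multiply by a cut-off function that equals one on $Q_r$ and vanishes near the parabolic boundary of $Q_{r'}$, and integrate up to time $t$. The error terms are bounded by $cX$. This proves \eqref{eq:cacc} without the term $\phi(|P|)$. For that term, \eqref{eq:X} gives $\phi(|P|)\,|Q_{r'}\cap\{|w|>l\}|\le lX$.
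\end{proof}

The next lemma is the superlinear estimate announced in the introduction. Put
\[
 \delta_0:=\frac{(n+1)p}n-2\in(0,1],\qquad\delta:=\min\Big\{\delta_0,\frac1n\Big\}.
\]

\begin{lemma}\label{lem:gain}
There is $c_0$ such that, under \eqref{eq:X}, for all $L\ge\max\{4l,c_0X\}$
\begin{gather}
 |Q_r\cap\{|w|>L\}|\le\frac{cLX}{\phi(L^{1+1/n}X^{-1/n})},\label{eq:meas}\\
 \int_{Q_r\cap\{|w|>L\}}|\sigma|\dz\le cX\Big(\frac XL\Big)^{1/n}.\label{eq:stress}
\end{gather}
If in addition $\phi'(1)=1$ and $X\le\min\{l/c_0,\,l^{n+1}\}$, then
\begin{equation}\label{eq:gain}
 \int_{Q_r\cap\{|w|>4l\}}\big(1+|w|+|\sigma|\big)\dz\le c\,X^{1+\frac1n}(1+X)\big(l^{-\delta}+l^{-2}\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $g:=(\min\{|w|,L\}-L/2)_+$ and $d:=(X/L)^{1/n}$. By \eqref{eq:cacc}, at every time the set $B_r\cap\{g>0\}$ has measure at most $cd^n$. This is at most $|B_r|/2$ if $c_0$ is large. We apply the Sobolev--Poincar\'e and H\"older inequalities on $B_r$ to $f:=\phi(g/(c_1d))$ and obtain
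\[
 \int_{B_r}f\dx\le cd\int_{B_r}|\nabla f|\dx
 =\frac c{c_1}\int_{B_r}\phi'\Big(\frac g{c_1d}\Big)|\nabla g|\dx
 \le\frac c{c_1}\int_{B_r}\big(f+\phi(|\nabla g|)\big)\dx .
\]
For large $c_1$ the term with $f$ is absorbed. We have $\phi(|\nabla g|)\le c(e+\phi(|P|))\mathbf 1_{\{L/2<|w|\le L\}}$. Integrating in time and using \eqref{eq:cacc}, we get
\[
 \phi(L/d)\,|Q_r\cap\{|w|>L\}|\le cLX,
\]
which is \eqref{eq:meas}.

By \eqref{eq:young}, $|\sigma|\le\phi'(L/d)+ed/L$. Hence \eqref{eq:meas} and \eqref{eq:cacc} give
\[
 \int_{Q_r\cap\{L<|w|\le2L\}}|\sigma|\dz\le cXd .
\]
Summing over the levels $2^iL$, $i\ge0$, proves \eqref{eq:stress}.

Under the additional hypotheses, $L/d\ge1$ for all $L\ge4l$, so $\phi(L/d)\ge(L/d)^p/c$. Then \eqref{eq:meas} becomes
\[
 |Q_r\cap\{|w|>L\}|\le cX^{1+p/n}L^{-1-\delta_0}.
\]
Since $\delta_0>0$, summation gives $\int_{Q_r\cap\{|w|>L\}}|w|\dz\le cX^{1+p/n}L^{-\delta_0}$. These two bounds and \eqref{eq:stress}, all with $L=4l$, imply \eqref{eq:gain}.
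\end{proof}

\begin{corollary}\label{cor:basic}
Let $X>0$ satisfy $X\ge\int_{Q_{r'}}(|u|+|\sigma|+|\mu|)\dz$. Then for all $L>0$
\begin{equation}\label{eq:basic}
 \sup_{-r^2<t\le0}\int_{B_r}|u|\dx+\frac1L\int_{Q_r\cap\{|u|\le L\}}e\dz\le cX .
\end{equation}
For measurable $G\subset Q_r$, $s>0$ and $L\ge c_0X$,
\begin{equation}\label{eq:equi}
 \int_G|\sigma|\dz\le\phi'(s)|G|+\frac{cLX}s+cX\Big(\frac XL\Big)^{1/n}.
\end{equation}
\end{corollary}

\begin{proof}
For $P=0$ and $b=0$, \eqref{eq:X} holds for every $l>0$. Since $\nabla u=0$ almost everywhere on $\{u=0\}$, summing \eqref{eq:cacc} over dyadic levels gives \eqref{eq:basic}. For \eqref{eq:equi}, use \eqref{eq:young} and \eqref{eq:basic} on $\{|u|\le L\}$, and \eqref{eq:stress} on the complement.
\end{proof}

\section{Comparison and linearization}

In this section $\phi'(1)=1$, and $u$ is an approximable solution near $\overline{Q_1}$. We measure the distance from an affine map by the excess
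\[
 \E(r,P):=\inf_{b\in\R^N}\fint_{Q_r}\frac{|u-Px-b|}r\dz+\fint_{Q_r}|\sigma-A(P)|\dz .
\]
It is continuous in $P$ and under the convergence in Definition~\ref{def}. So it suffices to prove the next two lemmas for energy solutions. To pass to the limit, one adjusts the constants and takes a convergent subsequence of the matrices that the lemmas provide.

\begin{lemma}\label{lem:comp}
For every $M\ge1$ there is $K=K(M)$ with the following property. For each $\eta>0$ there are $\theta\in(0,\frac18]$ and $m_0>0$, depending on $M$ and $\eta$, such that if $\E(1,0)\le M$ and $|\mu|(\overline{Q_1})\le m_0$, then
\[
 \E(\theta,P)\le\eta\quad\text{for some }P\text{ with }|P|\le K .
\]
\end{lemma}

\begin{proof}
Subtracting a constant, we have $\int_{Q_1}(|u|+|\sigma|)\dz\le cM$. Let $m\in(0,1]$ be an upper bound for $\|\mu\|_{L^1(Q_1)}$. In this proof constants may depend on $M$, and $\gamma$ denotes a positive exponent that may change from line to line.

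\emph{Step 1: truncation.} Let $Y(l,r):=\int_{Q_r\cap\{|u|>l\}}(|u|+|\sigma|)\dz$. We use \eqref{eq:gain} with $w=u$ and $X=Y(l,r')+m\le c$. For all large $l$ this gives
\[
 Y(4l,r)\le c\,l^{-\delta}\big(Y(l,r')+m\big).
\]
We apply this $\lceil2/\delta\rceil$ times, with radii between $1$ and $\frac34$, and obtain
\[
 Y(l,\tfrac34)\le c(l^{-2}+m)\qquad\text{for all }l\ge1 .
\]
By Lemma~\ref{lem:cacc}, the integral of $e$ over $Q_{1/2}\cap\{L<|u|\le2L\}$ is then at most $c(L^{-1}+Lm)$ for $L\ge2$. Put $k:=2m^{-1/2}$. Summing over dyadic levels and using \eqref{eq:basic} for the low ones, we find
\begin{equation}\label{eq:k}
 \int_{Q_{1/2}\cap\{|u|\le2k\}}e\dz\le c,\qquad
 \int_{Q_{1/2}\cap\{k<|u|\le2k\}}e\dz\le cm^{1/2},\qquad Y(k,\tfrac12)\le cm .
\end{equation}

Let $U:=S_k(u)$ and $F:=S_k'(u)\sigma$. By \eqref{eq:ren},
\[
 \partial_tU-\dv F=f,\qquad|f|\le c|\mu|+ck^{-1}e\,\mathbf 1_{\{k<|u|\le2k\}} .
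\]
Outside $\{k<|u|\le2k\}$ we have $F=A(\nabla U)$. So \eqref{eq:k} gives, with all integrals over $Q_{1/2}$,
\begin{equation}\label{eq:U}
\begin{gathered}
 \int|f|\dz\le cm,\qquad\int\big(\phi(|\nabla U|)+\phi^*(|F|)\big)\dz\le c,\\
 \int\phi^*(|F-A(\nabla U)|)\dz\le cm^{1/2},\qquad\int\big(|u-U|+|\sigma-A(\nabla U)|\big)\dz\le cm .
\end{gathered}
\end{equation}

\emph{Step 2: comparison.} Extend $U$ evenly and $F,f$ oddly across $t=0$. This preserves the equation $\partial_tU-\dv F=f$. Now mollify all three in space and time, and keep their names. They are smooth on the closure of $\mathcal Q:=(-\frac1{16},\frac1{16})\times B_{1/4}$, and $|U|\le2k$. If the mollification radius is small, the first two bounds in \eqref{eq:U} hold on $\mathcal Q$, and the last two hold on $Q_{1/4}$.

Let $h$ be the $\phi$-caloric map on $\mathcal Q$ that equals $U$ on the parabolic boundary. It exists by the theory of monotone operators. Testing with $(1-2k/|h|)_+h$, the gradient of a convex function of $h$, shows that $|h|\le2k$. Testing the difference of the two equations with $U-h$, we get for every time $\tau$
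\begin{multline}\label{eq:energy}
 \frac12\int_{B_{1/4}}|U-h|^2(\tau)\dx+\int_{\mathcal Q\cap\{t<\tau\}}(F-A(\nabla h)):\nabla(U-h)\dz\\
 \le4k\int_{\mathcal Q}|f|\dz\le cm^{1/2}.
\end{multline}
By Young's inequality, $\int_{\mathcal Q}\phi(|\nabla h|)\dz\le c$. Theorem~\ref{thm:hom} therefore gives $\|\nabla h\|_{C^{0,\beta}(Q_{1/8})}\le K$, with $K$ and $\beta$ independent of $m$.

For $\tau\le0$ we replace $F$ by $A(\nabla U)$ in \eqref{eq:energy}. By \eqref{eq:U} and Young's inequality, the error is at most $cs+cs^{-p/(p-1)}m^{1/2}$ for every $s\in(0,1]$, hence at most $cm^\gamma$. With \eqref{eq:mono} we obtain
\[
 \int_{Q_{1/4}}\Big(|U-h|^2+\phi_{|\nabla h|}(|\nabla U-\nabla h|)\Big)\dz\le cm^\gamma .
\]
On $Q_{1/8}$, where $|\nabla h|\le K$, the inequalities \eqref{eq:index}--\eqref{eq:mono} give
\[
 |A(\nabla U)-A(\nabla h)|\le cs^{p-1}+cs^{-1}\phi_{|\nabla h|}(|\nabla U-\nabla h|)\qquad(0<s\le1).
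\]
We choose $s$ to be a small power of $m$. Together with \eqref{eq:U} this yields
\[
 \int_{Q_{1/8}}\big(|u-h|+|\sigma-A(\nabla h)|\big)\dz\le cm^\gamma .
\]

\emph{Step 3: conclusion.} Let $P:=\nabla h(0)$. On $Q_\theta$ the oscillations of $\nabla h$ and $A(\nabla h)$ are at most $c\theta^\gamma$. Test the equation for $h$ with a cut-off function in $B_\theta$. This shows that the corresponding weighted mean of $h-Px$ varies by at most $c\theta^{1+\gamma}$ for $t\in(-\theta^2,0]$. Hence $|h-Px-b|\le c\theta^{1+\gamma}$ on $Q_\theta$ for some $b$, and
\[
 \E(\theta,P)\le c\theta^\gamma+c\theta^{-n-3}m^\gamma .
\]
Choose first $\theta$ and then $m=m_0$ small.
\end{proof}

The error in Lemma~\ref{lem:comp} is not linear in $\mu$, so it cannot be summed over all scales. Near a non-constant affine map we can do better.

\begin{lemma}\label{lem:lin}
For every $\Lambda\ge1$ there are $\theta\in(0,\frac1{16}]$, $\varepsilon>0$ and $c$, depending on $\Lambda$, with the following property. Let $\Lambda^{-1}\le|P|\le\Lambda$, $m:=|\mu|(\overline{Q_1})$ and $E:=\E(1,P)+m\le\varepsilon$. Then there is $P'$ with
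\[
 |P'-P|\le cE,\qquad\E(\theta,P')\le\tfrac12\E(1,P)+cm .
\]
\end{lemma}

\begin{proof}
We may assume $E>0$. Constants may depend on $\Lambda$. Let $w=u-Px-b$, where $b$ attains the infimum in $\E(1,P)$. Put
\[
 \Sigma:=A(P),\qquad D:=(\sigma-\Sigma):\nabla w\ge0,\qquad k:=E^{\frac1{7n}},\qquad Z:=\{k<|w|\le2k\}.
\]

\emph{Step 1: the set where $|w|$ is large.} Since $\int_{Q_1}(|w|+|\sigma-\Sigma|)\dz\le cE$, we have
\[
 \int_{Q_1\cap\{|w|>k/8\}}(1+|\sigma|)\dz\le cE/k .
\]
So \eqref{eq:X} holds with $l=k/8$, $r'=1$ and $X=cEk^{-2}=ck^{7n-2}$. For small $\varepsilon$ the hypotheses of \eqref{eq:gain} are satisfied, and we get
\begin{equation}\label{eq:tail}
 \int_{Q_{3/4}\cap\{|w|>k/2\}}\big(1+|w|+|\sigma|\big)\dz\le cE^{1+\frac1n}k^{-5}=cEk^2 .
\end{equation}
Therefore \eqref{eq:X} also holds with $l=k/2$, $r'=\frac34$ and $X=c(kE+m)$. Lemma~\ref{lem:cacc} gives
\begin{equation}\label{eq:zone}
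 \int_{Q_{5/8}\cap Z}(1+e)\dz\le ck(kE+m).
\end{equation}

\emph{Step 2: the set where $|w|$ is small.} Choose a smooth $T\ge0$ that equals $|y|^2/2$ for $|y|\le k$, is constant for $|y|\ge2k$, and satisfies $T(y)\le ck|y|$, $|T'|\le ck$ and $|T''|\le c$. Test \eqref{eq:ren} with a cut-off function between $Q_{1/2}$ and $Q_{5/8}$. The term with $T''$ equals $D$ on $\{|w|\le k\}$, is bounded by $c(1+e)$ on $Z$, and vanishes elsewhere. Hence
\begin{multline}\label{eq:D}
 \int_{Q_{1/2}\cap\{|w|\le k\}}D\dz\\
 \le ck\int_{Q_1}\big(|w|+|\sigma-\Sigma|+|\mu|\big)\dz+c\int_{Q_{5/8}\cap Z}(1+e)\dz\le ckE .
\end{multline}

\emph{Step 3: the linear system.} Let $W:=S_k(w)$, and let $\mathbb A$ be the derivative of $A$ at $P$. It is symmetric and positive definite, with bounds depending on $\Lambda$. By \eqref{eq:ren},
\begin{equation}\label{eq:W}
 \partial_tW-\dv(\mathbb A\nabla W)=f+\dv G,\qquad G:=S_k'(w)(\sigma-\Sigma)-\mathbb A\nabla W,
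\end{equation}
where $|f|\le c|\mu|+ck^{-1}(1+e)\mathbf 1_Z$. By \eqref{eq:zone},
\begin{equation}\label{eq:f}
 \|f\|_{L^1(Q_{1/2})}\le c(m+kE).
\end{equation}

Fix $s$ with $1<s<\min\{p,\frac q{q-1},1+\frac1{7n}\}$. Then $|\nabla w|^s+|\sigma-\Sigma|^s\le c(1+e)$. Let $\xi\in(0,1)$ be a small number, to be chosen below. By Assumption~\ref{ass} there is $d=d(\xi,\Lambda)>0$ such that
\begin{equation}\label{eq:taylor}
 |A(P+Y)-A(P)-\mathbb AY|\le\xi|Y|\qquad\text{for }|Y|\le d .
\end{equation}
Where $|\nabla w|>d$, we have $1+e\le c_dD$ by \eqref{eq:mono}. Consequently
\[
 |G|\le\xi|\nabla W|+G_0,\qquad G_0^s:=c_dD\,\mathbf 1_{\{|w|\le k\}}+c(1+e)\mathbf 1_Z .
\]
By \eqref{eq:zone} and \eqref{eq:D}, $\|G_0\|_{L^s(Q_{1/2})}\le c_dE^{(1+\frac1{7n})/s}$. This exponent is larger than one. So if $\varepsilon$ is small in terms of $\xi$, then
\begin{equation}\label{eq:G0}
 \|G_0\|_{L^s(Q_{1/2})}\le\xi E,\qquad k\le\xi .
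\end{equation}

We recall two facts about the constant coefficient system in \eqref{eq:W}. Its fundamental matrix is $\Gamma(t,x)=t^{-n/2}\Gamma(1,x/\sqrt t)$ for $t>0$, where $\Gamma(1,\cdot)$ is a Schwartz function. First, if $f_1,G_1$ vanish outside $Q_1$, then $W_1:=\Gamma*(f_1+\dv G_1)$ satisfies
\begin{equation}\label{eq:CZ}
 \|W_1\|_{L^1(Q_1)}+\|\nabla W_1\|_{L^s(Q_1)}\le c\|f_1\|_{L^1}+c\|G_1\|_{L^s}.
\end{equation}
This follows from Young's convolution inequality, as $s<\frac{n+2}{n+1}$, and from the parabolic Calder\'on--Zygmund estimate. Second, an integrable solution of the homogeneous system on $Q_1$ is smooth, and each of its derivatives is bounded on $Q_{1/2}$ by a multiple of its $L^1(Q_1)$-norm.

Combining these facts and scaling, we obtain for $Q_{2r}(z)\subset Q_{1/2}$
\[
 \|\nabla W\|_{L^s(Q_r(z))}\le c\|G\|_{L^s(Q_{2r}(z))}+cr^{-n-3}\big(\|W\|_{L^1(Q_{1/2})}+\|f\|_{L^1(Q_{1/2})}\big).
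\]
Let $\Xi$ be the supremum of $r^{n+3}\|\nabla W\|_{L^s(Q_r(z))}$ over all cylinders with $Q_{4r}(z)\subset Q_{1/2}$. It is finite. We can cover $Q_{2r}(z)$ by a bounded number of cylinders $Q_{r/2}(z')$ with $Q_{2r}(z')\subset Q_{4r}(z)$. Hence $\Xi\le c\xi\,\Xi+cE$. For small $\xi$ we conclude that $\Xi\le cE$, and so
\begin{equation}\label{eq:G}
 \|G\|_{L^s(Q_{1/8})}\le c\xi E .
\end{equation}

\emph{Step 4: decay.} Define $W_1$ from the restrictions of $f$ and $G$ to $Q_{1/8}$, and let $H:=W-W_1$. We have
\[
 \sigma-\Sigma-\mathbb A\nabla H=\mathbb A\nabla W_1+G+(\mathrm{Id}-S_k'(w))(\sigma-\Sigma).
\]
The last term and $w-W$ vanish on $\{|w|\le k\}$. So \eqref{eq:tail}, \eqref{eq:f} and \eqref{eq:G0}--\eqref{eq:G} give
\[
 \int_{Q_{1/8}}\big(|w-H|+|\sigma-\Sigma-\mathbb A\nabla H|\big)\dz\le c(m+\xi E).
\]
The map $H$ solves the homogeneous linear system on $Q_{1/8}$, and its $L^1$-norm there is at most $cE$. Thus its first and second derivatives are bounded by $cE$ on $Q_{1/16}$. Put $P':=P+\nabla H(0)$. Then $|P'-P|\le cE\le d$ for small $\varepsilon$. Taylor's formula for $H$ and \eqref{eq:taylor} yield
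\[
 \E(\theta,P')\le c\theta E+c\theta^{-n-3}(m+\xi E)\qquad\text{for }\theta\le\tfrac1{16}.
\]
The constant does not depend on $\theta$ or $\xi$. Choose $\theta$, then $\xi$, and finally $\varepsilon$ small enough.
\end{proof}

\section{Pointwise bounds of the gradient}

The scaling $u\mapsto r^{-1}u(r^2t,rx)$ leaves $\phi$ unchanged. It turns $\E(r,P)$ into $\E(1,P)$ and $r^{-n-1}|\mu|(\overline{Q_r})$ into the mass of $\overline{Q_1}$. If $r_j=\theta^jR$ with $\theta\le\frac12$, then
\begin{equation}\label{eq:sum}
 \sum_{j\ge0}\frac{|\mu|(\overline{Q_{r_j}})}{r_j^{n+1}}\le c\,\I(2R).
\end{equation}
In the next two lemmas $\phi'(1)=1$, and $u$ is an approximable solution near $\overline{Q_{2R}}$.

\begin{lemma}\label{lem:nondeg}
For every $\Lambda\ge1$ there are $\varepsilon_1>0$ and $c$, depending on $\Lambda$, such that if $\Lambda^{-1}\le|P|\le\Lambda$ and $E:=\E(R,P)+\I(2R)\le\varepsilon_1$, then
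\[
 \E(r,P)\le cE\qquad\text{for all }r\le R .
\]
\end{lemma}

\begin{proof}
We iterate Lemma~\ref{lem:lin}, with $2\Lambda$ in place of $\Lambda$, starting from $P_0=P$. Let $r_j=\theta^jR$, $E_j:=\E(r_j,P_j)$, and let $m_j$ be the $j$-th term in \eqref{eq:sum}. As long as the lemma applies,
\[
 E_{j+1}\le\tfrac12E_j+cm_j,\qquad|P_{j+1}-P_j|\le c(E_j+m_j).
\]
Summing and using \eqref{eq:sum}, we find $\sum_{i\le j+1}E_i+|P_{j+1}-P|\le cE$, with $c$ independent of $j$. If $\varepsilon_1$ is small, the lemma therefore applies at the next step as well. Since $A$ is Lipschitz continuous near $P$, we obtain $\E(r_j,P)\le E_j+c|P_j-P|\le cE$ for all $j$. For $r_{j+1}<r\le r_j$ we have $\E(r,P)\le\theta^{-n-3}\E(r_j,P)$.
\end{proof}

\begin{lemma}\label{lem:bound}
There are $\varepsilon_0>0$ and $K_0$ such that $\E(R,0)\le1$ and $\I(2R)\le\varepsilon_0$ imply $\E(r,0)\le K_0$ for all $r\le R$.
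\end{lemma}

\begin{proof}
For all $r$ and $P$,
\begin{equation}\label{eq:tri}
 \E(r,0)\le\E(r,P)+|P|+\phi'(|P|).
\end{equation}
Let $K=K(1)$ be the constant of Lemma~\ref{lem:comp}. Fix $\Lambda\ge\max\{K,1\}$ with $\Lambda^{-1}+\Lambda^{1-p}\le\frac12$, and take $\varepsilon_1\le1$ from Lemma~\ref{lem:nondeg}. Let $\theta$ and $m_0$ be given by Lemma~\ref{lem:comp} for $\eta=\varepsilon_1/2$. Choose $\varepsilon_0\le\varepsilon_1/2$ so small that the right-hand side of \eqref{eq:sum} is at most $m_0$. Put $r_j=\theta^jR$.

Suppose that $\E(r_j,0)\le1$, as is true for $j=0$. Then $\E(r_{j+1},P)\le\varepsilon_1/2$ for some $P$ with $|P|\le\Lambda$. If $|P|<\Lambda^{-1}$, then \eqref{eq:tri} gives $\E(r_{j+1},0)\le1$, and we repeat the argument. Otherwise Lemma~\ref{lem:nondeg} and \eqref{eq:tri} bound $\E(r,0)$ for all $r\le r_{j+1}$. In either case $\E(r_j,0)\le c$ for all $j$, and the intermediate radii cost a factor $\theta^{-n-3}$.
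\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Replace $u$ by $R^{-1}(u(t_0+\alpha R^2t,x_0+Rx)-b)$ and $\phi$ by $\alpha\phi$. This reduces the claim to $z_0=0$, $R=\alpha=1$ and $b=0$. We do not assume $\phi'(1)=1$. Let $M\in(0,\infty)$ be any number with
\begin{equation}\label{eq:M}
 \fint_{Q_1}(|u|+|\sigma|)\dz+\I(1)\le M .
\end{equation}
For a small constant $\tau>0$, define $\lambda>0$ by $\min\{\lambda,\rho(\lambda)\}=M/\tau$. Put $a:=\phi'(\lambda)/\lambda$ and $\kappa:=\min\{1,\sqrt a\}$. Since $\rho(\lambda)=\lambda a^{(n+1)/2}$, we have
\begin{equation}\label{eq:lambda}
 \lambda\kappa^{n+1}=M/\tau .
\end{equation}
Define
\begin{equation}\label{eq:scale}
 \tilde u(t,x):=\frac{u(\kappa^2t/a,\kappa x)}{\lambda\kappa},\qquad
 \tilde\phi(s):=\frac{\phi(\lambda s)}{\lambda\phi'(\lambda)} .
\end{equation}
Then $\tilde\phi$ satisfies Assumption~\ref{ass} with the same $p,q,\omega$, and $\tilde\phi'(1)=1$. The cylinder $Q_r$ in the new variables corresponds to
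\[
 Q_r':=(-\kappa^2r^2/a,0]\times B_{\kappa r}\subset Q_r .
\]
The map $\tilde u$ is an approximable solution for $\tilde\phi$, with a datum $\tilde\mu$ such that $|\tilde\mu|(Q_r)=|\mu|(Q_r')/(\lambda\kappa^{n+1})$. By \eqref{eq:lambda}, its potential satisfies $\tilde\I(1)\le\tau$.

Next we estimate the excess $\tilde\E$ of $\tilde u$. We have $|\mu|(\overline{Q_{3/4}})\le cM$. So Corollary~\ref{cor:basic} applies to the approximations $u_j$, for large $j$, with $r=\frac12$, $r'=\frac34$ and $X=cM$. In the limit, \eqref{eq:basic} gives
\[
 \fint_{Q_{1/2}}|\tilde u|\dz\le\frac{cM}{\lambda\kappa^{n+1}}=c\tau .
\]
We use \eqref{eq:equi} with $G=Q'_{1/2}$, $s=\sqrt\tau\,\lambda$ and $L=\lambda\kappa$. This is allowed for small $\tau$, because $M/L=\tau\kappa^n\le\tau$. Since $\phi'(\lambda)|Q'_{1/2}|\eqsim\lambda\kappa^{n+2}$, we obtain
\[
 \fint_{Q_{1/2}}|\tilde\sigma|\dz=\fint_{Q'_{1/2}}\frac{|\sigma|}{\phi'(\lambda)}\dz
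 \le\tau^{\frac{p-1}2}+c\tau^{\frac12}+c\tau^{1+\frac1n}.
\]
Fix $\tau\le\varepsilon_0$ so small that $\tilde\E(\frac12,0)\le1$. Lemma~\ref{lem:bound} yields
\begin{equation}\label{eq:all}
 \tilde\E(r,0)\le K_0\qquad\text{for all }r\le\tfrac12 .
\end{equation}
At a Lebesgue point this gives $\phi'(|\nabla u(0)|)\le K_0\phi'(\lambda)$, and hence $|\nabla u(0)|\le c\lambda$. Therefore
\[
 \min\{|\nabla u(0)|,\rho(|\nabla u(0)|)\}\le c\min\{\lambda,\rho(\lambda)\}=cM/\tau .\qedhere
\]
\end{proof}

The change of variables \eqref{eq:scale} depends only on $M$ and $\phi$. Thus, for a fixed radius, one change of variables gives \eqref{eq:all} at every centre where \eqref{eq:M} holds with the same $M$. This is used in the two remaining proofs. We write $\E(z,r,P)$ for the excess on $Q_r(z)$.

\begin{proof}[Proof of Theorem~\ref{thm:cont}]
The claim is local. By the preceding observation we may assume that $\phi'(1)=1$ and $\E(z,r,0)\le K_0$ for all $z$ in the region considered and all $r\le\frac12$.

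Let $\eta,\gamma\in(0,1)$. By Lemma~\ref{lem:comp} and the hypothesis on $\mu$, there is $r>0$ such that for every $z$
\[
 \I(z,r)\le\eta,\qquad\E(z,r,P_z)\le\eta\quad\text{for some }P_z\text{ with }|P_z|\le K(K_0).
\]
Let $z'\in Q_{r/2}(z)$ be a Lebesgue point. Then $\E(z',r/2,P_z)\le c\eta$. If $|P_z|\ge\gamma$ and $\eta$ is small in terms of $\gamma$, Lemma~\ref{lem:nondeg} gives
\[
 |\sigma(z')-A(P_z)|\le c_\gamma\eta .
\]
If $|P_z|<\gamma$, then Theorem~\ref{thm:main} and \eqref{eq:tri} give
\[
 \min\{|\nabla u(z')|,\rho(|\nabla u(z')|)\}\le c(\eta+\gamma^{p-1}).
\]
Choosing first $\gamma$ and then $\eta$ small, we make the essential oscillation of $\sigma$ on $Q_{r/2}(z)$ arbitrarily small, uniformly in $z$. Hence $\sigma$ and $\nabla u=A^{-1}(\sigma)$ have continuous representatives.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ex}]
The data $\mu_j$ satisfy the conditions in Definition~\ref{def}. Since $u_j$ has zero initial and boundary values, the proof of Lemma~\ref{lem:cacc} with $w=u_j$ needs no cut-off function. After extension by zero, \eqref{eq:meas} and \eqref{eq:equi} hold on $J\times\Omega$ with $X=1+|\mu|(J\times\Omega)$. Because $p>\frac{2n}{n+1}$, they show that $g_j:=(u_j,A(\nabla u_j))$ is bounded in $L^1(J\times\Omega)$ and equi-integrable. It remains to prove that $(g_j)$ is precompact in $L^1_{\loc}$.

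Let $\mathcal K\subset J\times\Omega$ be compact and $\gamma>0$. By Fubini's theorem, the potentials of $\mu_j$ satisfy
\begin{equation}\label{eq:fubini}
 \int_{\mathcal K}\I_j(z,r)\dz\le crX .
\end{equation}
Fix a small radius $R$. By \eqref{eq:fubini}, the right-hand side of \eqref{eq:main} for $u_j$, with $\alpha=1$ and $b=0$, is bounded independently of $j$ outside a set of centres of measure at most $\gamma$. Outside this set \eqref{eq:all} holds, after a change of variables that does not depend on $j$.

Now let $\eta>0$. By \eqref{eq:fubini}, the smallness condition on the measure in Lemma~\ref{lem:comp} holds at a sufficiently small scale, independent of $j$, outside a second set of measure at most $\gamma$. We apply that lemma and return to the original variables. This gives an arbitrarily small cylinder $C$, independent of $j$, such that
\[
 \fint_{z+C}|g_j-\langle g_j\rangle_{z+C}|\,dz'\le\eta
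\]
for all $z\in\mathcal K$ outside a set of measure at most $2\gamma$. Here $\langle\cdot\rangle$ denotes the mean value.

By equi-integrability, the integral of the left-hand side over $z\in\mathcal K$ is small uniformly in $j$ if $\gamma$ and $\eta$ are small. Hence, on compact subsets of the interior of $\mathcal K$, the maps $g_j$ are uniformly close in $L^1$ to their convolutions with the fixed kernel $|C|^{-2}\mathbf 1_C*\mathbf 1_{-C}$. These convolutions form a precompact family, so $(g_j)$ is precompact in $L^1_{\loc}$. By equi-integrability a subsequence converges in $L^1(J\times\Omega)$, and its limit is an approximable solution.
\end{proof}

\end{document}
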